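\documentclass[reqno,a4paper,10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\newtheorem{problem}{Problem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
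\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}

\begin{document}

\title[A Castelnuovo theorem for rational surface singularities]{A Castelnuovo theorem for smoothings of rational surface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every new surface in the stable reduction of a smoothing of a rational surface singularity is rational. The statement holds on every component of the deformation space, including those on which Koll\'ar's conjecture fails. It follows from a structure theorem for semistable models: their exceptional components can be ordered so that each one, with the earlier ones as its boundary, has a log canonical divisor which is not pseudo-effective. The proof uses contact structures and the Heegaard Floer homology of the link. As applications, we extend Abhyankar's theorem on exceptional divisors to varieties of any dimension whose surface sections have rational singularities, and we show that the motivic Milnor fiber of a smoothing with Milnor number $\mu$ is $1+\mu\LL$.
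\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The classical descriptions of smoothings of a rational surface singularity are birational in nature. On the Artin component, the family has a simultaneous resolution after a base change; Artin~\cite{Artin}. For a quotient singularity, the total space has a small modification with canonical singularities; Koll\'ar and Shepherd-Barron~\cite{KSB}. For a sandwiched singularity, it is a germ on a blow-up of $\CC^2\times\Delta$; de Jong and van Straten~\cite{dJvS}. Park and Shin~\cite{PS22} connected the last two descriptions by the minimal model program, and related them to Pinkham's smoothings of negative weight~\cite{Pinkham}.

Koll\'ar~\cite[Conjecture~6.2.1]{Kollar} proposed a description of this kind for all rational surface singularities. Park and Shin~\cite{PS26} have recently disproved his conjecture. So it is natural to ask which part of the birational picture is valid in general.

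We answer this question for the surfaces that lie over the singular point of the total space. All of them are ruled, and those that occur in the stable reduction are rational. Cohomology shows only that they have geometric genus zero, which leaves room for Enriques surfaces and for surfaces of general type. We exclude these by symplectic topology. The same argument applies to reducible surfaces, and it gives an inductive structure on every semistable model.

\subsection{Koll\'ar's conjecture and stable reduction}

Let $\cX\to\Delta$ be a one-parameter smoothing of a rational surface singularity $(X,p)$. After a finite base change it has a semistable model. The relative canonical model of the latter is a projective bimeromorphic morphism $\cU\to\cX$ such that $K_{\cU}$ is relatively ample and the central fiber $U_0$ is semi-log canonical. We call it the \emph{stable reduction}. One component of $U_0$ is birational to $X$. The others are projective surfaces lying over $p$, and we call them \emph{exceptional}.

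Koll\'ar's conjecture asserts that $\bigoplus_{m\ge0}\cO_{\cX}(mK_{\cX})$ is finitely generated. It holds whenever $U_0$ has no exceptional component, which is the case for quotient singularities. Park and Shin~\cite[Theorems~III and~IV]{PS26} proved it when every node of the resolution graph has self-intersection number at most $-(v+3)$, where $v$ is its valency. They also gave counterexamples with one node, of self-intersection number $-(v+2)$ or $-(v+1)$. Thus a general theory has to allow exceptional components. We determine their birational type.

\begin{maintheorem}[Theorem~\ref{thm:stable}]\label{main:stable}
In the stable reduction of any smoothing of any rational surface singularity, every exceptional component is a rational surface and every double curve is a rational curve.
\end{maintheorem}

\subsection{A Castelnuovo criterion for semistable models}

The central result of the paper concerns an arbitrary semistable model. It characterizes rational singularities among smoothable ones whose links are rational homology spheres.

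\begin{maintheorem}[Theorem~\ref{thm:order}, Theorem~\ref{thm:castelnuovo}]\label{main:order}
Let $(X,p)$ be a normal surface singularity whose link is a rational homology sphere. Let $T$ be the union of the exceptional components of a semistable model of a smoothing of $X$. The following are equivalent.
\begin{enumerate}[(a)]
\item $(X,p)$ is rational.
\item $H^0(T,\omega_T)=0$.
\item The components of $T$ can be numbered $S_1,\dotsc,S_N$ so that, for every $i$, the divisor
\[
K_{S_i}+(S_1+\dotsb+S_{i-1})|_{S_i}
\]
is not pseudo-effective.
\end{enumerate}
\end{maintheorem}

The substance is the implication from (a) to (c). Castelnuovo's rationality criterion for a projective surface requires the second plurigenus. In the local situation the geometric genus is enough.

\subsection{Exceptional divisors}

Abhyankar~\cite{Abhyankar} proved that exceptional divisors over a smooth variety are ruled. By Hacon and McKernan~\cite{HM}, exceptional divisors over a variety of klt type are uniruled. This covers families whose central fiber is klt; see also Chen and Esser~\cite{CE}. Rational surface singularities are far from this range. For instance, the total spaces of the counterexamples in~\cite{PS26} are not of klt type, since otherwise their canonical algebras would be finitely generated by~\cite{BCHM}.

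\begin{maintheorem}[Theorem~\ref{thm:abhyankar}]\label{main:abhyankar}
Let $V$ be a complex algebraic variety of dimension $n\ge2$. Suppose that at every point of $V$ there is a regular sequence of length $n-2$ which cuts out a smooth point or a rational surface singularity. Then every exceptional divisor over $V$ is uniruled.
\end{maintheorem}

It is not sufficient to assume that $V$ itself has rational singularities; Example~\ref{ex:enriques}.

\subsection{Milnor fibers}

Write $\LL$ for the class of the affine line in the Grothendieck ring of complex varieties.

\begin{maintheorem}[Theorem~\ref{thm:structure}, Theorem~\ref{thm:motivic}]\label{main:motivic}
For every semistable model of a smoothing of a rational surface singularity $(X,p)$, the dual complex of the central fiber is collapsible and the fiber over $p$ is rationally chain connected. The motivic Milnor fiber is $1+\mu\LL$, where $\mu$ is the Milnor number.
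\end{maintheorem}

The first assertion may be compared with the results of de Fernex, Koll\'ar and Xu~\cite{dFKX} on dual complexes of klt singularities. The last one computes the contribution of a rational surface singularity to the specialization map of Nicaise and Shinder~\cite{NS}.

\subsection{The method}

Suppose that the canonical divisor of a union $T$ of exceptional components is pseudo-effective on each component. The part of the Milnor fiber which specializes to $T$ is bounded by a graph manifold $H$. We construct a contact structure on $H$ for which the \emph{other} side of $H$ is weakly convex. The other side is then a symplectic filling with disconnected boundary, and the link of $X$ is one of the boundary components. This is impossible by theorems of N\'emethi~\cite{Nemethi} and Ozsv\'ath and Szab\'o~\cite{OS}.

The ingredients have a history. Convex symplectic manifolds with disconnected boundary were found by McDuff~\cite{McDuff} on cotangent bundles of Riemann surfaces. Contact structures tangent or transverse to the fibers of a circle bundle or a Seifert fibration were studied by Giroux~\cite{Giroux} and by Lisca and Mati\'c~\cite{LM}. Toric models for the corners of a plumbing appear in Gay and Stipsicz~\cite{GS}. We combine these models at the triple points of a semistable degeneration, and we give the construction in full.

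Our results do not restore finite generation, and they do not list the components of the deformation space. They describe what the smoothings on all components have in common.

\subsection{Organization}

Section~\ref{sec:prelim} collects the facts on semistable models and fillings that we use. In Section~\ref{sec:weightings} we turn pseudo-effectivity into a numerical datum, called a weighting. A weighting gives a contact structure in Section~\ref{sec:contact} and a filling in Section~\ref{sec:filling}. Theorems~\ref{main:stable} and~\ref{main:order} are proved in Section~\ref{sec:structure}, and the applications in Section~\ref{sec:applications}. Section~\ref{sec:examples} contains examples.

\subsection*{Notations}

We work over $\CC$. Germs are represented by small Stein spaces, which we shrink when necessary. The coordinate of the disk $\Delta$ is $t$. A smooth point counts as a rational singularity. A surface is \emph{ruled} if it is birational to the product of a curve and $\PP^1$.

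\section{Semistable models and symplectic fillings}\label{sec:prelim}

Let $(X,p)$ be a normal surface singularity and let $\cX\to\Delta$ be a one-parameter deformation of it, not necessarily a smoothing.

\subsection{Semistable models}

\begin{definition}
A \emph{semistable model} of $\cX\to\Delta$ is a projective bimeromorphic morphism $\pi\colon\cY\to\cX$, defined after a finite base change of $\Delta$, such that
\begin{enumerate}[(i)]
\item $\cY$ is smooth and the central fiber $Y_0$ is a reduced simple normal crossing divisor,
\item $\pi$ is an isomorphism over a neighborhood of $X\setminus\{p\}$.
\end{enumerate}
For a smoothing we require that $\pi$ is an isomorphism over $\cX\setminus\{p\}$.
\end{definition}

We keep the notation $\cX$ after the base change. Write $Y_0=S_0\cup S_1\cup\dotsb\cup S_N$, where $S_0$ is the proper transform of $X$. Then $S_0\to X$ is a resolution, and the \emph{exceptional components} $S_1,\dotsc,S_N$ are smooth projective surfaces. A \emph{double curve} is an irreducible component of some $S_i\cap S_j$. The \emph{dual complex} of $Y_0$ has a vertex for each component, an edge for each double curve, and a triangle for each triple point.

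Semistable models exist by~\cite{KKMS}; see also Koll\'ar--Mori~\cite[Theorem~7.17]{KM}. One may start the construction from a log resolution containing any given prime divisor $F$ over $\cX$ with center $p$. Then some exceptional component dominates $F$.

\subsection{Fillings}

A compact symplectic $4$-manifold $(W,\omega)$ has \emph{weakly convex boundary} if there is a $1$-form $\alpha$ on $\partial W$ with
\[
\alpha\wedge d\alpha>0\quad\text{and}\quad\alpha\wedge\omega|_{\partial W}>0
\]
for the boundary orientation. The link of a rational surface singularity is an $L$-space; N\'emethi~\cite[Theorems~6.3 and~8.3]{Nemethi}. So Ozsv\'ath--Szab\'o~\cite[Theorem~1.4]{OS} gives the following.

\begin{theorem}[N\'emethi, Ozsv\'ath--Szab\'o]\label{thm:OS}
Let $W$ be a compact connected symplectic $4$-manifold with weakly convex boundary. If one component of $\partial W$ is diffeomorphic to the link of a rational surface singularity, then $\partial W$ is connected.
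\end{theorem}

\subsection{A K\"ahler form adapted to the triple points}

At each triple point of $Y_0$ we fix coordinates $(z_1,z_2,z_3)$ on $\cY$ with $t=z_1z_2z_3$. Put $\theta_j=\arg z_j$.

\begin{lemma}\label{lem:kahler}
There is a K\"ahler form $\Omega$ on $\cY$ which is a positive constant multiple of $\sum_j d|z_j|^2\wedge d\theta_j$ near each triple point.
\end{lemma}

\begin{proof}
Since $\pi$ is projective, $\cY$ has a K\"ahler form. Near a triple point it has a potential $\varphi$. After subtracting a pluriharmonic function, we have $\varphi(0)=0$ and $\varphi\ge c|z|^2$ on a small ball, for some $c>0$. Replace $\varphi$ by a regularized maximum of $\varphi$ and $\frac c2|z|^2+\delta$, with $\delta>0$ small. The new potential is strictly plurisubharmonic. It equals the second function near $0$ and equals $\varphi$ near the boundary of the ball.
\end{proof}

We fix $\Omega$, and we fix $r>0$ such that the polydisks of radius $3r$ about the triple points are disjoint and $\Omega$ has the above form on them. We call these polydisks the \emph{charts}.

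Embed $\cX$ in an affine space, and let $\mathbb{B}$ be a small closed ball centered at $p$. For $0<t\ll1$, put
\[
M=Y_t\cap\pi^{-1}(\mathbb{B}).
\]
This is a resolution of $X_t\cap\mathbb{B}$, and $\partial M$ is diffeomorphic to the link of $X$. Every irreducible component of $X_t\cap\mathbb{B}$ reaches the boundary and the link is connected, so $M$ is connected. The boundary is strictly pseudoconvex, and a K\"ahler form is positive on its complex tangencies. Hence $(M,\Omega)$ has weakly convex boundary.

In a chart, put
\[
u=(u_1,u_2)=(|z_1|^2-|z_3|^2,\ |z_2|^2-|z_3|^2).
\]
For $t>0$, the map $(u_1,u_2,\theta_1,\theta_2)$ is a diffeomorphism from $\{z_1z_2z_3=t\}\subset\CC^3$ onto $\RR^2\times T^2$. We have $\theta_3=-\theta_1-\theta_2$ there. So, up to a positive constant,
\begin{equation}\label{eq:action-angle}
\Omega|_{Y_t}=du_1\wedge d\theta_1+du_2\wedge d\theta_2.
\end{equation}

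Let $\Phi_t$ be the symplectic parallel transport from $Y_0$ to $Y_t$ along the positive real axis. On any compact subset of the smooth locus of $Y_0$, it is defined for small $t\ge0$ and is a symplectic embedding.

\begin{lemma}\label{lem:transport}
In a chart, $\Phi_t$ preserves $u$ and the arguments of the two nonzero coordinates.
\end{lemma}

\begin{proof}
The transport is the flow of $\dot z_j=\overline{z_kz_l}/\Sigma$, where $\{j,k,l\}=\{1,2,3\}$ and $\Sigma=|z_1z_2|^2+|z_2z_3|^2+|z_3z_1|^2$. Along the flow, $\bar z_j\dot z_j=t/\Sigma$ is real and independent of $j$.
\end{proof}

\section{Weightings}\label{sec:weightings}

Fix a nonempty subset $I\subset\{1,\dotsc,N\}$ and put $T_I=\bigcup_{i\in I}S_i$. For $i\in I$, we divide the double curves on $S_i$ into two divisors
\[
D_i^I=\sum_{j\in I\setminus\{i\}}S_j|_{S_i},\qquad B_i^I=\sum_{k\notin I}S_k|_{S_i},
\]
where $k=0$ is allowed. The canonical divisor of $T_I$ restricts to $K_{S_i}+D_i^I$ on $S_i$.

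The components of the divisors $B_i^I$ are called the \emph{outer curves}. There is at least one, because $Y_0$ is connected. An outer curve $C$ lies on exactly one $S_i$ with $i\in I$. Its normal bundle $N_C$ and its self-intersection number $C^2$ are always taken in that surface.

\begin{definition}\label{def:weighting}
A \emph{weighting} of $I$ assigns a positive integer $n_C$ to each outer curve $C$ so that, for every $i\in I$ and every component $C$ of $B_i^I$,
\begin{enumerate}[(i)]
\item $n_C=1$ if $C$ meets $D_i^I$,
\item $k_C:=\bigl(K_{S_i}+D_i^I-\sum_{C'\subset B_i^I}(n_{C'}-1)C'\bigr)\cdot C\ge0$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:dichotomy}
If $I$ has no weighting, then for some $i\in I$ there is an effective nef divisor $A$ on $S_i$, supported on $B_i^I$, such that $(K_{S_i}+D_i^I)\cdot A<0$.
\end{lemma}

\begin{proof}
Assume that there is no such $A$ for any $i$. Fix $i\in I$ and drop the indices. We contract components of $B$ one by one.

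Suppose that we have reached $\sigma\colon S\to\bar S$, where $\bar S$ is smooth and the exceptional curves of $\sigma$ are components of $B$ disjoint from $D$. Let $\bar D$ and $\bar B$ be the images of $D$ and $B$. Suppose that a component $\bar C$ of $\bar B$ satisfies $(K_{\bar S}+\bar D)\cdot\bar C<0$. Then $\bar C^2<0$, for otherwise we could take $A=\sigma^*\bar C$. As $\bar C$ is not a component of $\bar D$, we have $\bar D\cdot\bar C\ge0$ and hence $K_{\bar S}\cdot\bar C<0$. So $\bar C$ is a $(-1)$-curve, and then $\bar D\cdot\bar C=0$. We contract it.

When the process stops, we have
\[
K_S+D=\sigma^*(K_{\bar S}+\bar D)+\sum_{C\subset B}(n_C-1)C
\]
with integers $n_C\ge1$, and $n_C=1$ unless $C$ is contracted. The first term on the right is nonnegative on every component of $B$. Doing this for all $i\in I$, we obtain a weighting.
\end{proof}

We rewrite $k_C$ in the form needed below. A \emph{corner} is a triple point which lies on an outer curve. It is of the \emph{first kind} if exactly one of the three components through it belongs to $T_I$, and of the \emph{second kind} if two do. In both cases exactly two outer curves $C$ and $C'$ pass through the corner $q$. Put
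\[
m_{C,q}=\begin{cases}n_{C'}&\text{if $q$ is of the first kind},\\0&\text{if $q$ is of the second kind}.\end{cases}
\]
The number $D_i^I\cdot C$ counts the corners of the second kind on $C$. So adjunction gives
\begin{equation}\label{eq:k}
k_C=2g(C)-2-n_C\,C^2-\sum_{q\in C}(m_{C,q}-1).
\end{equation}

\section{From weightings to contact structures}\label{sec:contact}

We attach to $I$ a closed oriented $3$-manifold $H$, possibly disconnected, with a nowhere zero vector field $R$. We then show that a weighting gives a positive contact structure transverse to $R$.

\subsection{The corners}

Let $q$ be a corner, and let $C$, $C'$ be the outer curves through it. Number the coordinates of the chart so that
\[
\{z_3=0\}\subset T_I,\qquad\{z_2=0\}\not\subset T_I,\qquad C=\{z_2=z_3=0\}.
\]
On the component of $T_I$ containing $C$ we use the coordinates $(z,w)=(z_1,z_2)$, so that $C=\{w=0\}$. The corresponding coordinates $(z',w')$ for $C'$, together with a function $f$ on $\RR^2$ and a vector $(a_1,b_1)$, are given in the following table.
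\[
\begin{array}{l|c|c|c|c}
&C'&(z',w')&f(u)&(a_1,b_1)\\ \hline
\text{first kind}&z_1=z_3=0&(z_2,z_1)&\min(u_2,\,u_1)&(1,0)\\
\text{second kind}&z_1=z_2=0&(z_3,z_2)&\max(u_2,\,u_2-u_1)&(-1,1)
\end{array}
\]
On the part of $Y_0$ in the chart, $f(u)$ is positive exactly on $T_I\setminus(C\cup C')$.

The region $\{f\ge1\}\subset\RR^2$ is bounded by two half-lines, with inward normals $(0,1)$ and $(a_1,b_1)$. We round its vertex so that the inward normal always lies in the cone spanned by these two vectors. Let $G_q$ be the resulting region.

Let $\gamma\colon[\frac13,\frac23]\to\partial G_q$ parametrize an arc which runs from the first half-line to the second and contains the rounded part in its interior. Choose a smooth map $(a,b)\colon[0,1]\to\RR^2\setminus\{0\}$ which equals $(0,1)$ on $[0,\frac13]$, equals $(a_1,b_1)$ on $[\frac23,1]$, and is an inward normal of $G_q$ at $\gamma(s)$ for $s\in[\frac13,\frac23]$. Then $\gamma'$ is a positive multiple of $(-b,a)$.

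\subsection{The graph manifold}

For an outer curve $C$, let $C^\circ$ be the complement in $C$ of the open disks of radius $r$ about its corners. Choose a Hermitian metric on $N_C$ for which the normal coordinate vector ($\partial_w$ or $\partial_{w'}$) has length one over the disks of radius $2r$. Let $P_C\to C^\circ$ be the unit circle bundle.

For a corner $q$, let $Q_q=[0,1]\times T^2$ with coordinates $(s,\theta_1,\theta_2)$, and put $\theta_3=-\theta_1-\theta_2$. We glue $Q_q$ to $P_C$ along $s=0$ and to $P_{C'}$ along $s=1$. On the collars we use
\[
|z|=re^{-s},\qquad|z'|=re^{s-1},
\]
and we identify the arguments of $z,w,z',w'$ with the angles $\theta_j$ according to the definitions of these coordinates. The result is $H$.

We orient $P_C$ by $\vol=d\theta\wedge dx\wedge dy$, where $\theta$ is the angle in the fiber and $x+iy$ is a holomorphic coordinate on $C$. This is the boundary orientation of the disk bundle. We orient $Q_q$ by $\vol=ds\wedge d\theta_2\wedge d\theta_1$. Finally, put
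\[
R=\partial_\theta\ \text{ on }P_C,\qquad R=a(s)\,\partial_{\theta_1}+b(s)\,\partial_{\theta_2}\ \text{ on }Q_q.
\]
The table shows that the orientations and the vector fields agree on both collars.

\subsection{The contact form}

\begin{proposition}\label{prop:contact}
If $I$ has a weighting, then there is a $1$-form $\alpha$ on $H$ with $\alpha\wedge d\alpha>0$ and $\alpha(R)>0$.
\end{proposition}

\begin{proof}
We first construct a form $\alpha_0$ with $\alpha_0(R)=0$ which is a positive contact form outside finitely many fibers. We then perturb it.

\emph{Step 1: The corners.} On $Q_q$, put
\[
\phi=m_{C,q}\,\theta_1+n_C\,\theta_2,\qquad\nu=b\,d\theta_1-a\,d\theta_2.
\]
We have
\begin{equation}\label{eq:phase}
\phi=m_{C,q}\arg z+n_C\arg w=m_{C',q}\arg z'+n_{C'}\arg w'.
\end{equation}
Indeed, both sides are $n_{C'}\theta_1+n_C\theta_2$ at a corner of the first kind. At a corner of the second kind they are both $\theta_2$, by Definition~\ref{def:weighting}(i). In both cases
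\[
d\phi(R)=m_{C,q}\,a+n_C\,b>0.
\]
For a positive function $\kappa(s)$ equal to $1$ near $s=0$ and $s=1$, define
\[
\alpha_0=\kappa\cos\phi\,ds+\sin\phi\,\nu.
\]
Then $\alpha_0(R)=0$ and
\[
\alpha_0\wedge d\alpha_0=\kappa\,ds\wedge d\phi\wedge\nu+\sin^2\phi\,\nu\wedge d\nu
=\kappa\,d\phi(R)\,\vol+\sin^2\phi\,\nu\wedge d\nu.
\]
The last term is independent of $\kappa$ and vanishes for $s\notin[\frac13,\frac23]$. So $\alpha_0$ is a positive contact form if $\kappa$ is large on that interval.

Near $s=0$ we have $\nu=d\arg z$, and near $s=1$ we have $\nu=-d\arg z'$. Therefore
\begin{equation}\label{eq:ends}
\alpha_0=\re\Bigl(-e^{i\phi}\frac{dz}{z}\Bigr)\ \text{ near }s=0,\qquad
\alpha_0=\re\Bigl(e^{i\phi}\frac{dz'}{z'}\Bigr)\ \text{ near }s=1.
\end{equation}

\emph{Step 2: The circle bundles.} Fix an outer curve $C$ and put $n=n_C$. A smooth section of $K_C\otimes N_C^{-n}$ over $C^\circ$ is the same as a complex $1$-form $\lambda$ on $P_C$ which is locally of the form
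\[
\lambda=e^{in\theta}h(z)\,dz
\]
with $h$ smooth. By~\eqref{eq:phase}, the forms in~\eqref{eq:ends} prescribe such a section near $\partial C^\circ$. Around the corner $q$, its coefficient $h$ has winding number $m_{C,q}-1$.

The bundle $K_C\otimes N_C^{-n}$ has degree $2g(C)-2-nC^2$ on $C$. So by~\eqref{eq:k} its Euler number on $C^\circ$, relative to the prescribed section, is $k_C$. Since $C^\circ$ is connected and $k_C\ge0$, the section extends over $C^\circ$ with exactly $k_C$ zeros. We may arrange that $h(z)=z$ near each zero, in a holomorphic coordinate and a unitary trivialization.

Put $\alpha_0=\re\lambda$ on $P_C$. Then $\alpha_0(R)=0$. Up to a multiple of $dx\wedge dy$, we have $d\alpha_0=-n\,d\theta\wedge\im\lambda$. Hence
\[
\alpha_0\wedge d\alpha_0=n\,d\theta\wedge\re\lambda\wedge\im\lambda=n|h|^2\,\vol.
\]
Thus $\alpha_0$ is a smooth form on $H$, and it is a positive contact form away from the fibers over the zeros.

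\emph{Step 3: The perturbation.} By a partition of unity, choose a $1$-form $\beta$ on $H$ with $\beta(R)>0$ which equals $d\theta+x\,dy-y\,dx$ near each of these fibers. Put $\alpha=\alpha_0+\delta\beta$ with $0<\delta<1$. Then $\alpha(R)>0$.

Near such a fiber, $\lambda=e^{in\theta}z\,dz$, so $d\alpha_0=-n\,d\theta\wedge\im\lambda$ holds exactly. It follows that
\[
\alpha_0\wedge d\beta=0,\qquad|\beta\wedge d\alpha_0|\le n|z|^2\,\vol,\qquad\beta\wedge d\beta=2\,\vol.
\]
Therefore
\[
\alpha\wedge d\alpha\ge\bigl((1-\delta)n|z|^2+2\delta^2\bigr)\vol>0
\]
on a neighborhood of the fiber which does not depend on $\delta$. On the compact complement of these neighborhoods, $\alpha\wedge d\alpha>0$ for small $\delta$.
\end{proof}

\section{From contact structures to fillings}\label{sec:filling}

We now place $H$ in $M$ so that the kernel of $\Omega|_H$ is close to $R$.

\begin{proposition}\label{prop:filling}
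Suppose that $I$ has a weighting. Then for $0<t\ll1$ there is a compact $4$-dimensional submanifold $W\subset M$ whose boundary is the disjoint union of $\partial M$ and a copy of $H$, and $(W,\Omega)$ has weakly convex boundary.
\end{proposition}

\begin{proof}
Fix $\alpha$ as in Proposition~\ref{prop:contact}. We will choose a small $\epsilon>0$, and then a small $t>0$.

\emph{Step 1: The embedding.} For an outer curve $C\subset S_i$ with $i\in I$, let $\tau_C$ be the normal exponential map of the K\"ahler metric of $S_i$. It embeds a neighborhood of the zero section of $N_C$ into $S_i$. Over the disks of radius $2r$ about the corners, it is the identity in the coordinates $(z,w)$ or $(z',w')$, because the metric is flat there.

For each corner $q$, extend $\epsilon^2\gamma$ to a regular parametrization
\[
\gamma_\epsilon\colon[0,1]\to\partial(\epsilon^2G_q)
\]
of a longer arc, as follows. For $s$ near $0$, let $\gamma_\epsilon(s)=(r^2e^{-2s},\epsilon^2)$. This is the value of $u$ at the points of $Y_0$ with $|z|=re^{-s}$ and $|w|=\epsilon$. For $s$ near $1$, let $\gamma_\epsilon(s)$ be the value of $u$ at the points with $|z'|=re^{s-1}$ and $|w'|=\epsilon$. These values lie on the two half-lines, so the extension exists when $\epsilon\ll r$. On all of $[0,1]$, the vector $\gamma_\epsilon'$ is a positive multiple of $(-b,a)$.

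Define $\iota\colon H\to M$ by
\[
\iota(v)=\Phi_t(\tau_C(\epsilon v))\ \text{ on }P_C,\qquad
\iota(s,\theta_1,\theta_2)=(\gamma_\epsilon(s),\theta_1,\theta_2)\ \text{ on }Q_q,
\]
where the second formula uses the coordinates $(u,\theta_1,\theta_2)$ on $Y_t$. By Lemma~\ref{lem:transport}, the formulas agree on the collars. The curves $C^\circ$ are compact and disjoint. So $\iota$ is an embedding into the interior of $M$ when $\epsilon$ is small and $t$ is small compared with $\epsilon$. Denote its image by $H_t$.

\emph{Step 2: The restriction of $\Omega$.} On $Q_q$, equation~\eqref{eq:action-angle} shows that $\iota^*\Omega$ is a positive multiple of
\[
ds\wedge(-b\,d\theta_1+a\,d\theta_2),
\]
which is the contraction of $\vol$ with $R$. Hence $\alpha\wedge\iota^*\Omega$ is a positive multiple of $\alpha(R)\,\vol$ there.

On $P_C$, the form $\iota^*\Omega$ does not depend on $t$, because $\Phi_t$ is symplectic. As $\epsilon\to0$, the maps $v\mapsto\tau_C(\epsilon v)$ converge in $C^1$ to the bundle projection. So $\iota^*\Omega$ converges uniformly to the pullback of the area form $\Omega|_C$. The product of $\alpha$ with this pullback is positive, since $\alpha(R)>0$. We can therefore fix $\epsilon$ so that
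\begin{equation}\label{eq:dominate}
\alpha\wedge\iota^*\Omega>0\quad\text{on }H.
\end{equation}

\emph{Step 3: The two sides.} As $t\to0$, the hypersurface $H_t$ converges to a subset $H_0$ of $T_I$. It consists of the sets $\tau_C(\epsilon P_C)$ and, at each corner, of the points of $Y_0$ with $u\in\gamma_\epsilon([0,1])$. It is the frontier in $Y_0$ of a compact set $V\subset T_I$, obtained by deleting from $T_I$ a neighborhood of the outer curves.

Work in the part of $\cY$ where $t$ is real and nonnegative. Near $H_0$, the union of the $H_t$ has two sides. The positive side is given by $|v|>\epsilon$ in the coordinates $\Phi_t(\tau_C(v))$, and by $u\in\operatorname{int}(\epsilon^2G_q)$ at a corner. These descriptions agree on the collars. On $Y_0$, the positive side is the side of $V$. So the sign extends to a locally constant function on $Y_0\setminus H_0$, which is negative on $S_0$.

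It then extends to a neighborhood of the compact set $Y_0\cap\pi^{-1}(\mathbb{B})$, with the $H_t$ removed. In particular it extends to $M\setminus H_t$ for small $t$, and it is negative on $\partial M$.

Let $W$ be the union of $H_t$ and the negative part of $M$. Then $\partial W=\partial M\sqcup H_t$. Along $P_C$, the manifold $W$ lies on the side $|v|\le\epsilon$. So the boundary orientation of $H_t$ is the orientation of $H$ chosen in Section~\ref{sec:contact}. The boundary is weakly convex along $H_t$ by Proposition~\ref{prop:contact} and~\eqref{eq:dominate}, and along $\partial M$ by strict pseudoconvexity.
\end{proof}

\begin{theorem}\label{thm:key}
Let $\cY$ be a semistable model of a one-parameter deformation of a rational surface singularity. For every nonempty $I\subset\{1,\dotsc,N\}$, there are $i\in I$ and an effective nef divisor $A$ supported on $B_i^I$ such that
\[
(K_{S_i}+D_i^I)\cdot A<0.
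\]
In particular, $K_{S_i}+D_i^I$ is not pseudo-effective.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:dichotomy}, it is enough to show that $I$ has no weighting. Suppose that it has one. Let $W'$ be the connected component of the manifold $W$ of Proposition~\ref{prop:filling} which contains $\partial M$. By Theorem~\ref{thm:OS}, we have $\partial W'=\partial M$. Then $W'$ is open and closed in the connected manifold $M$, so $W'=M$. But $W'$ is disjoint from $H_t$, which is nonempty. This is a contradiction.
\end{proof}

\section{The structure of semistable models}\label{sec:structure}

\subsection{Ordering the components}

For a numbering $S_1,\dotsc,S_N$ of the exceptional components, put
\[
D_i^{<}=(S_1+\dotsb+S_{i-1})|_{S_i}.
\]

\begin{theorem}\label{thm:order}
Let $\cY$ be a semistable model of a one-parameter deformation of a rational surface singularity. Its exceptional components can be numbered so that no $K_{S_i}+D_i^{<}$ is pseudo-effective. In particular, every exceptional component is ruled.
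\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:key} to the set of all exceptional components, and call the resulting component $S_N$. Remove it and repeat. Since $D_i^{<}$ is effective, $K_{S_i}$ is not pseudo-effective either. So $S_i$ is ruled.
\end{proof}

\begin{corollary}\label{cor:ruled}
Let $\cX\to\Delta$ be a one-parameter deformation of a rational surface singularity $(X,p)$. Every prime divisor over $\cX$ with center $p$ is ruled.
\end{corollary}

\begin{proof}
It is dominated by an exceptional component of a semistable model.
\end{proof}

The converse of Theorem~\ref{thm:order} is cohomological. Let $T=S_1\cup\dotsb\cup S_N$ and $D_0=S_0\cap T$. If the link of $X$ is a rational homology sphere, then the components of $D_0$ are rational and its dual graph is a forest. So $H^1(\cO_{D_0})=0$.

\begin{theorem}\label{thm:castelnuovo}
The conditions (a), (b), (c) of Theorem~\ref{main:order} are equivalent.
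\end{theorem}

\begin{proof}
Theorem~\ref{thm:order} shows that (a) implies (c).

Assume (c). The sheaf $\cO_T$ has a filtration with quotients $\cO_{S_i}(-D_i^{<})$. Their second cohomology groups vanish by Serre duality. Hence $H^2(\cO_T)=0$, which is dual to (b).

Assume (b). The fibers of $S_0\to X$ have dimension at most one. So the sequence
\[
0\to\cO_{S_0}(-D_0)\to\cO_{Y_0}\to\cO_T\to0
\]
gives $R^2\pi_*\cO_{Y_0}=0$. Hence $R^2\pi_*\cO_{\cY}=0$ by Nakayama's lemma. The total space $\cX$ is a Cohen--Macaulay $3$-fold with an isolated singularity, so $R^1\pi_*\cO_{\cY}\cong H^2_p(\cO_{\cX})=0$. It follows that $H^1(\cO_{Y_0})=0$. The exact sequence
\[
H^1(\cO_{Y_0})\to H^1(\cO_{S_0})\oplus H^1(\cO_T)\to H^1(\cO_{D_0})=0
\]
now gives $H^1(\cO_{S_0})=0$, which is (a).
\end{proof}

\subsection{The strata and the dual complex}

For the rest of this section, $X$ is rational and the exceptional components are numbered as in Theorem~\ref{thm:order}.

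\begin{lemma}\label{lem:surface}
For each $i\ge1$, the dual graph of $D_i^{<}$ is a forest, and one of the following holds.
\begin{enumerate}[(i)]
\item $S_i$ is rational, and so are all components of $D_i^{<}$.
\item $S_i$ is ruled over a curve of positive genus, and $D_i^{<}$ consists of components of fibers and at most one section.
\end{enumerate}
\end{lemma}

\begin{proof}
Drop the indices. If $S$ is rational, then $H^1(\cO_D)$ injects into $H^2(\cO_S(-D))=0$. This gives the assertions.

Otherwise, let $F$ be a general fiber of the Albanese fibration of $S$. Run the $(K_S+D)$-minimal model program; see~\cite[Theorem~3.47]{KM}. Every extremal ray which occurs is spanned by a rational curve, so every step takes place over the Albanese curve. Since $K_S+D$ is not pseudo-effective, the program ends with a Mori fiber space over that curve. Hence $(K_S+D)\cdot F<0$, that is, $D\cdot F\le1$. This gives (ii). The fibers are trees and a section meets each of them once, so the dual graph of $D$ is a forest.
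\end{proof}

\begin{theorem}\label{thm:structure}
Let $\pi\colon\cY\to\cX$ be a semistable model of a one-parameter deformation of a rational surface singularity $(X,p)$.
\begin{enumerate}[(1)]
\item The dual complex of $Y_0$ is collapsible.
\item If $S_i$ is an irrational exceptional component, then $D_i^{<}$ contains exactly one section of its ruling. Every irrational double curve is this section for exactly one $i$.
\item The fiber $\pi^{-1}(p)$ is rationally chain connected.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mathcal{D}$ be the dual complex. We treat its vertices in the order $0,N,N-1,\dotsc,1$, and at each vertex we remove all the remaining triangles containing it. When we come to the vertex $i$, these triangles are the edges of the dual graph of $D_i^{<}$, or of $D_0$ if $i=0$. That graph is a forest. A leaf of it is an edge of $\mathcal{D}$ which lies on exactly one remaining triangle. So the triangles can be removed by elementary collapses. Hence $\mathcal{D}$ collapses to a connected graph, and $H^2(\mathcal{D},\CC)=0$.

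The total space $\cX$ has rational singularities; Elkik~\cite{Elkik}. So $H^1(\cO_{Y_0})=0$. Consider the Mayer--Vietoris spectral sequence for $\cO_{Y_0}$. A holomorphic function on $S_0$ is constant on $S_0\cap\pi^{-1}(p)$, so $E_2^{j,0}=H^j(\mathcal{D},\CC)$ for $j\ge1$. The exact sequence of low degree terms is
\[
0\to H^1(\mathcal{D},\CC)\to H^1(\cO_{Y_0})\to
\ker\Bigl(\bigoplus_iH^1(\cO_{S_i})\to\bigoplus_CH^1(\cO_C)\Bigr)\to H^2(\mathcal{D},\CC),
\]
where $C$ runs over the double curves. Thus $H^1(\mathcal{D},\CC)=0$. So the graph obtained above is a tree, which proves (1).

The kernel in the sequence also vanishes. Hence
\begin{equation}\label{eq:genus}
\sum_{i\ge1}h^1(\cO_{S_i})\le\sum_Cg(C).
\end{equation}
An irrational double curve $C$ does not lie on $S_0$. So $C\subset S_j\cap S_i$ with $1\le j<i$. By Lemma~\ref{lem:surface}, it is the only section in $D_i^{<}$, and $g(C)=h^1(\cO_{S_i})$. The assignment $C\mapsto S_i$ is therefore injective. By~\eqref{eq:genus}, its image contains every irrational exceptional component. This proves (2).

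We claim that any two points of $S_i$ are joined by a chain of rational curves in $S_1\cup\dotsb\cup S_i$. This is clear if $S_i$ is rational. Otherwise, by (2), the fibers of the ruling join all points of $S_i$ to one earlier component, and the claim follows by induction. The fiber $\pi^{-1}(p)$ is connected, and its remaining components are rational curves on $S_0$. This proves (3).
\end{proof}

\subsection{Minimal models and the stable reduction}

Let $\cX\to\Delta$ be a smoothing. We run the semistable minimal model program for $\cY$ over $\cX$; see Koll\'ar--Mori~\cite[Chapter~7]{KM}, and Fujino~\cite{Fujino} for the analytic setting. It produces
\[
\cY\dashrightarrow\cY^m\longrightarrow\cU\longrightarrow\cX.
\]
Here $\cY^m$ is terminal, the pair $(\cY^m,Y_0^m)$ is dlt, and $K_{\cY^m}$ is nef over $\cX$. The second map is crepant, and $\cU$ is the stable reduction. By a double curve of $U_0$ we mean a one-dimensional component of its singular locus.

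\begin{theorem}\label{thm:stable}
Let $\cX\to\Delta$ be a smoothing of a rational surface singularity. All exceptional components and all double curves of $Y_0^m$ and of $U_0$ are rational.
\end{theorem}

\begin{proof}
The strata of $Y_0^m$ are the log canonical centers of $(\cY^m,Y_0^m)$. Discrepancies increase strictly over the loci modified by the program; see~\cite[Lemma~3.38]{KM}. So $\cY^m\dashrightarrow\cY$ is an isomorphism at the general point of each stratum. Thus each stratum of $Y_0^m$ is birational to a stratum of $Y_0$, and we say that the latter \emph{survives}.

Suppose that an irrational exceptional component survives. Let $S_i$ be the one with the largest index, and let $S$ be its transform in $Y_0^m$. Since $\cY^m$ is smooth in codimension two, adjunction gives
\[
K_{\cY^m}|_S=K_S+D,
\]
where $D$ is the sum of the double curves on $S$. The surface $S$ has rational singularities, so its Albanese fibration is a morphism. Let $F$ be a general fiber. As $K_S+D$ is nef, we have $D\cdot F\ge2$.

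The horizontal components of $D$ come from surviving irrational double curves on $S_i$. None of these lies on $S_0$. By Lemma~\ref{lem:surface}, those in $D_i^{<}$ contribute at most $1$ to $D\cdot F$. So one of them lies on a surviving component $S_k$ with $k>i$. It belongs to $D_k^{<}$, hence $S_k$ is irrational by the same lemma. This contradicts the choice of $i$.

So all surviving exceptional components are rational. An irrational double curve lies on an irrational component by Theorem~\ref{thm:structure}(2), and therefore it does not survive. This proves the theorem for $Y_0^m$.

Each exceptional component of $U_0$ is birational to one of $Y_0^m$. A double curve of $U_0$ is a log canonical center of $(\cU,U_0)$. Since $\cY^m\to\cU$ is crepant, it is the image of a stratum of $Y_0^m$ lying over $p$. So it is rational.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{The motivic Milnor fiber}

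Let $\pi\colon\cY\to\cX$ be a semistable model of a smoothing. For a nonempty set $J\subset\{0,\dotsc,N\}$, let $Y_J^\circ$ be the set of points which lie on $S_j$ exactly when $j\in J$. The \emph{motivic Milnor fiber}, with the monodromy action forgotten, is the class
\[
\psi=\sum_J(1-\LL)^{|J|-1}\,[Y_J^\circ\cap\pi^{-1}(p)]
\]
in the Grothendieck ring of complex varieties; see Denef--Loeser~\cite{DL} and Nicaise--Shinder~\cite{NS}.

\begin{theorem}\label{thm:motivic}
For a smoothing of a rational surface singularity with Milnor number $\mu$, we have $\psi=1+\mu\LL$.
\end{theorem}

\begin{proof}
Let $E=S_0\cap\pi^{-1}(p)$. Let $N_1$ be the number of double curves and let $N_2$ be the number of triple points. In terms of closed strata,
\[
\psi=[E]+\sum_{i=1}^N[S_i]-[\PP^1]\sum_C[C]+N_2[\PP^2].
\]
We compute modulo the additive subgroup $\mathbb{Z}\cdot\LL$. Since $E$ is a point or a tree of rational curves, $[E]\equiv1$. A smooth projective surface ruled over a curve $C$ has class congruent to $[\PP^1][C]$. So the irrational terms cancel in pairs by Theorem~\ref{thm:structure}(2). Each remaining term, other than $[E]$, is the class of a rational surface and is congruent to $1+\LL^2$. Hence
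\[
\psi\equiv1+(N-N_1+N_2)(1+\LL^2).
\]
The dual complex has $N+1$ vertices and is contractible, so $N-N_1+N_2=0$. Thus $\psi=1+c\LL$ for an integer $c$.

The Euler characteristic of $\psi$ is that of the Milnor fiber $M$; A'Campo~\cite{ACampo}. We have $b_1(M)=0$ by Greuel--Steenbrink~\cite{GrSt}. Therefore $c=b_2(M)=\mu$.
\end{proof}

\begin{remark}
The same cancellation takes place among the birational types of the surfaces $S_i$, $\PP^1\times C$ and $\PP^2$. So for an algebraic smoothing, after the base change, the pair $(\cX,X)$ has B-rational singularities in the sense of Kontsevich--Tschinkel~\cite{KT}.
\end{remark}

\subsection{Smoothings of negative weight}

Park and Shin~\cite{PS22} study smoothings of negative weight through the compactified Milnor fiber. For a singularity with a big node, this surface is rational because it contains a smooth rational curve of positive self-intersection. No condition on the node is needed.

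\begin{corollary}\label{cor:pinkham}
Let $X$ be a weighted homogeneous rational surface singularity. The compactified Milnor fiber of every smoothing of $X$ of negative weight is a rational surface.
\end{corollary}

\begin{proof}
Write the total space as $\Spec A$, where $A$ is positively graded and $t$ has degree one. The compactified Milnor fiber is $\Proj A$. It is the exceptional divisor of the weighted blow-up of the vertex, so it is ruled by Corollary~\ref{cor:ruled}. Its open subset $\{t\ne0\}$ is diffeomorphic to the interior of the Milnor fiber, which has $b_1=0$. Hence a smooth model of $\Proj A$ has irregularity zero.
\end{proof}

\subsection{Degenerations of projective surfaces}

\begin{corollary}\label{cor:global}
Let $\cZ\to\Delta$ be a flat projective family whose central fiber $Z_0$ is an irreducible normal surface with rational singularities. Let $\cZ'\to\Delta$ be a projective family with normal total space, bimeromorphic over $\Delta$ to a finite base change of $\cZ$. Then every component of $Z_0'$ other than the proper transform of $Z_0$ is ruled.
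\end{corollary}

\begin{proof}
We may replace $\cZ$ by its base change. Such a component is an exceptional divisor over $\cZ$ with center in $Z_0$. If the center is a singular point of $Z_0$, we apply Corollary~\ref{cor:ruled}. Otherwise $\cZ$ is smooth at the general point of the center, and we apply Abhyankar's theorem.
\end{proof}

For example, let $Z$ be a smooth projective surface which is not ruled. Then no family bimeromorphic to $Z\times\Delta$ has as its central fiber a ruled surface with rational singularities. If $p_g(Z)>0$, this can be seen from the geometric genus. The corollary also covers Enriques surfaces and surfaces of general type with $p_g=0$.

\subsection{Abhyankar's theorem in higher dimensions}

\begin{theorem}\label{thm:abhyankar}
Let $V$ be a complex algebraic variety of dimension $n\ge2$. Suppose that for each closed point $x\in V$ there is a regular sequence $t_1,\dotsc,t_{n-2}$ such that $\cO_{V,x}/(t_1,\dotsc,t_{n-2})$ is a rational surface singularity. Then every exceptional prime divisor over $V$ is uniruled.
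\end{theorem}

\begin{proof}
Let $F$ be an exceptional prime divisor on a resolution $V'\to V$, and let $x$ be a point of its image. Put $A=\mathbb{A}^{n-2}$. After shrinking $V$ around $x$, the map $(t_1,\dotsc,t_{n-2})\colon V\to A$ is flat and all its fibers are normal surfaces with rational singularities; Elkik~\cite{Elkik}.

Suppose first that $F$ dominates $A$. For a general $a\in A$, the map $V'_a\to V_a$ is a resolution which contracts the curve $F_a$. So the components of $F_a$ are rational, and $F$ is uniruled.

Suppose now that $F$ does not dominate $A$. The valuation of $F$ is then nontrivial on $\CC(A)$. The residue field of its restriction has transcendence degree at least $(n-1)-2=\dim A-1$. So the restriction is divisorial; see~\cite[Lemma~2.45]{KM}. That is, there are a projective birational morphism $A'\to A$ with $A'$ smooth and a prime divisor $P\subset A'$ dominated by $F$.

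The fiber product $V_1=V\times_AA'$ is flat over $A'$ with normal fibers. So it is a normal variety birational to $V$. Replacing $V'$ by a higher model, we may assume that it maps to $V_1$. Let $F_1$ be the image of $F$ in $V_1$.

\emph{Case 1: $F_1$ is a divisor.} Then $F$ is birational to $F_1$, which is a component of $V\times_AP$. The divisor $P$ is exceptional over $A$, because $F$ is exceptional over $V$. By Abhyankar's theorem, a general point of $P$ lies on a rational curve $\ell\subset P$ which is contracted in $A$. The curves $\{y\}\times\ell$ cover a dense subset of $F_1$.

\emph{Case 2: $F_1$ has codimension at least two.} Let $\Gamma\subset A'$ be a general complete intersection curve, and let $a\in\Gamma\cap P$. Then $a$ is a general point of $P$. By Bertini's theorem, $V'\times_{A'}\Gamma$ is a resolution of the $3$-fold $V_\Gamma=V_1\times_{A'}\Gamma$. The components of $F_a$ are divisors on this resolution, and their images in $V_\Gamma$ have dimension at most one.

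If the image of a component is a point, the component is ruled by Corollary~\ref{cor:ruled}. If the image is a curve, then $V_\Gamma$ is smooth at its general point, since the fiber over $a$ is normal. In that case the component is ruled by Abhyankar's theorem. So the general fibers of $F\to P$ are covered by rational curves, and $F$ is uniruled.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}[The divisor in Theorem~\ref{thm:key}]
Consider the smoothing $x^2+y^3+z^5=t^{30}$ of $E_8$. The boundary of the resolved compactified Milnor fiber is a $(-1)$-curve meeting three curves of self-intersection numbers $-2$, $-3$, $-5$. None of the four curves is nef. After three contractions, the last one becomes a cuspidal rational curve $\bar C$ with $\bar C^2=1$ and $K\cdot\bar C=-1$. Its pullback is a divisor $A$ as in Theorem~\ref{thm:key}. So $A$ takes over the role that the line at infinity plays in the compactifications of~\cite{PS22}.

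For $x^2+y^3+z^7=t^{42}$, the corresponding surface is a K3 surface and its boundary consists of $(-2)$-curves. The constant weights $n_C=1$ satisfy the conditions of Definition~\ref{def:weighting}. Here the link is an integral homology sphere, but the singularity is not rational.
\end{example}

\begin{example}[Exceptional components do occur]
The singularity $W(p,q,r)$ of~\cite{PS22} has a $\mathbb{Q}$-Gorenstein smoothing with $\mu=0$; Wahl~\cite{Wahl}. If its stable reduction $\cU\to\cX$ were small, it would be an isomorphism, because $K_{\cX}$ is $\mathbb{Q}$-Cartier. But $W(p,q,r)$ is log canonical only for $p=q=r=0$. So in all other cases $U_0$ has an exceptional component.
\end{example}

\begin{example}[A rational total space is not enough]\label{ex:enriques}
Let $Z$ be an Enriques surface, or a surface of general type with $p_g=0$. Let $\cX$ be the cone over $Z$ for a sufficiently ample line bundle. It has a rational singularity. A general function $t$ of degree one makes $\cX$ a smoothing of the normal cone over a smooth curve of positive genus. The blow-up of the vertex is a semistable model with $T=Z$. Condition (b) of Theorem~\ref{main:order} holds and condition (c) fails. So the hypothesis on the link cannot be dropped from Theorem~\ref{main:order}, and Theorem~\ref{main:abhyankar} does not extend to all varieties with rational singularities.
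\end{example}

The statement of Theorem~\ref{thm:key} is algebraic, while its proof depends on Theorem~\ref{thm:OS}.

\begin{problem}
Find an algebraic proof of Theorem~\ref{thm:key}. Decide whether it holds in positive or mixed characteristic.
\end{problem}

\end{document}
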